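\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Punctured spheres as embedded minimal hypersurfaces]
{Punctured spheres as embedded minimal hypersurfaces of finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of L\'opez and Ros, a complete embedded minimal surface in $\R^3$ with finite total curvature and genus zero is a plane or a catenoid. We prove that the corresponding statement is false in high dimensions. For every $n\ge34$ and every $k\ge4$ not divisible by three, the sphere $\Sp^n$ with $k$ points removed embeds in $\R^{n+1}$ as a complete minimal hypersurface of finite total curvature. In particular, the topology of the compactification does not bound the number of ends. The examples consist of nearly parallel sheets joined by catenoidal necks, which are placed at points and along pairs of linked spheres. The proof combines a Lyapunov--Schmidt reduction with a spectral gap estimate for the necks.
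\end{abstract}

\maketitle

\section{Introduction}

Let $M^n\subset\R^{n+1}$ be a complete, connected, embedded minimal hypersurface with second fundamental form $A$. It has \emph{finite total curvature} if
\[
\int_M|A|^n<\infty .
\]
In this case $M$ is diffeomorphic to a closed manifold $\overline M$ with $k<\infty$ points removed, one for each end. This is classical for $n=2$ and is due to M.~Anderson \cite{An} for $n\ge3$. A basic problem is to decide which pairs $(\overline M,k)$ occur.

\medskip
For $n=2$ there are strong obstructions. F.~J.~L\'opez and A.~Ros \cite{LR} proved that if $\overline M=\Sp^2$, then $M$ is a plane or a catenoid. D.~Hoffman and W.~Meeks conjectured that $k\le g+2$ when $\overline M$ has genus $g$. W.~Meeks, J.~P\'erez and A.~Ros \cite{MPR} showed that $k$ is bounded in terms of $g$.

For $n\ge3$, R.~Schoen \cite{Sc} proved that $k=2$ forces $M$ to be a catenoid. C.~Li \cite{Li} bounded $k$ in terms of the Morse index and the nullity. Recently O.~Chodosh and M.~Gianocca \cite{CG} showed that the catenoid is the only example of index one. The argument of L\'opez and Ros relies on the Weierstrass representation, and to our knowledge the following question has not been decided in any dimension $n\ge3$.

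\medskip\noindent
{\bf Question.} {\it If $\overline M=\Sp^n$, must $M$ be a hyperplane or a catenoid? Is the number of its ends at least bounded?}

\medskip
Several gluing constructions are available in higher dimensions. S.~Fakhi and F.~Pacard \cite{FP} found immersed examples of finite total curvature with arbitrarily many ends. S.~Kaabachi and F.~Pacard \cite{KP} built embedded periodic analogues of Riemann's surfaces. The work closest to ours is that of A.~Coutant \cite{Co}, who obtained embedded examples of finite total curvature with arbitrarily many ends; see also S.~Aryan and A.~McWeeney \cite{AM}. As in the construction of M.~Traizet \cite{Tr} in $\R^3$, Coutant joins parallel hyperplanes by small catenoids placed at a balanced configuration of points.

Necks placed at points give a punctured sphere only if there is a single neck between each pair of consecutive sheets. For $k\ge3$ such a configuration is never balanced, because the lowest neck interacts with just one other neck. A neck placed along a sphere creates homology as well. However, the homology of two such necks cancels if the two spheres are linked. We write
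\[
X=(\xi,x',y')\in\R\times\R^{n-4}\times\R^3=\R^n
\]
and use the pair
\begin{equation}\label{link}
\Gamma_1=\{y'=0,\ \xi^2+|x'|^2=1\},\qquad
\Gamma_2=\{x'=0,\ (\xi-1)^2+|y'|^2=\lambda^2\},
\end{equation}
with $\lambda$ small. Our main result answers both parts of the question in the negative.

\begin{theorem}\label{main}
Let $n\ge34$, and let $k\ge4$ be an integer not divisible by $3$. There is a complete, properly embedded minimal hypersurface $M\subset\R^{n+1}$ of finite total curvature which is diffeomorphic to the standard sphere $\Sp^n$ with $k$ points removed. It is invariant under $O(n-4)\times O(3)$.
\end{theorem}

\begin{remark}
For $n\ge34$, the theorem rules out analogues of the L\'opez--Ros theorem, of the Hoffman--Meeks inequality and of the bound in \cite{MPR}. The number $34$ comes from the estimate \eqref{dimension}, and we have no reason to think that it is optimal. We do not decide the question for $3\le n\le33$, nor whether multiples of $3$ occur as values of $k$.
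\end{remark}

We now describe the proof. We use two kinds of exact minimal hypersurfaces.
\begin{itemize}
\item A \emph{block} is a catenoid whose upper end is joined to a hyperplane by a neck of thickness $\tau$ along $\Gamma_1$. It has three ends.
\item A \emph{connector} is a compact hypersurface with boundary, made of two graphs joined by a neck along $\Gamma_2$. The neck has thickness $t$ when $\Gamma_2$ is scaled to radius one.
\end{itemize}
In both cases the curvature of the sphere is balanced by the slope of the lower sheet. For a connector, this slope is produced by the neck along $\Gamma_1$. We stack $m$ blocks and finish with a hyperplane or a catenoid. A connector joins the top sheet of each block to the bottom sheet of the next piece. This gives $3m+1$ or $3m+2$ ends.

The difficulty is that $\Gamma_1$ and $\Gamma_2$ have different symmetry groups, so each neck must be perturbed in a way that varies along its sphere. The unstable mode of the catenoid then causes resonances, and the translation mode produces eigenvalues of relative size $\tau^2$. We avoid the resonances by the choice of $\tau$, and we control the translation mode by an explicit expansion. As a result, the inverse of the Jacobi operator is bounded by $C\tau^{-2}$. On the other hand, $\Gamma_2$ has codimension $n-3$, so a connector disturbs its neighbours only by $O(t^{n-4})$. For $\tau\sim t^6$ and $n$ large, this gain exceeds the loss.

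Joining sheets by catenoidal necks under a balancing condition follows \cite{Tr} and the doubling constructions of N.~Kapouleas \cite{Ka}. The weighted analysis near a catenoid, and the use of a transversal field that is vertical on its ends, are as in \cite{FP,KP}. Choosing the small parameter in a spectral gap goes back to A.~Malchiodi and M.~Montenegro \cite{MM} and, for hypersurfaces, to F.~Mahmoudi, R.~Mazzeo and F.~Pacard \cite{MMP}. The pieces are matched by a nonlinear version of the Schwarz alternating method.

\medskip
{\bf Structure of the paper.}
\begin{itemize}
\item[1.] Section \ref{sec2} constructs the blocks and connectors and develops their perturbation theory.
\item[2.] Section \ref{sec3} matches the pieces and proves Theorem \ref{main}.
\item[3.] Appendix \ref{appA} contains the expansion for the translation mode. Appendix \ref{appB} collects auxiliary facts.
\end{itemize}

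\medskip
{\bf Notation and preliminary results.}
Points of $\R^{n+1}$ are written $P=(X,z)$. For a hypersurface with unit normal $\nu$, the mean curvature $H$ is defined by $\Delta P=H\nu$, and $L=\Delta+|A|^2$ is the Jacobi operator. For a graph with upward normal,
\[
H=\cM u:=\dv\frac{\nabla u}{\sqrt{1+|\nabla u|^2}} .
\]
For $d\ge3$ put
\[
G_d(r)=\int_r^\infty\frac{du}{\sqrt{u^{2d-2}-1}}=\frac{r^{2-d}}{d-2}+O(r^{4-3d}),\qquad T_d=G_d(1).
\]
The $d$-dimensional catenoid is
\[
K_d=\bigl\{(w,z)\in\R^d\times\R:\ |w|\ge1,\ z=\pm(T_d-G_d(|w|))\bigr\}.
\]
We orient it upward on the upper half, so that the horizontal components of its normal are $\nu_i=-w_i|w|^{-d}$. Constants $C$ do not depend on the small parameters. In compactness arguments we pass to subsequences without comment.

\section{Finite dimensional reduction}\label{sec2}

Let $n\ge34$ and $j+c=n$. For $X=(x,y)\in\R^{j+1}\times\R^{c-1}$ set
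\[
s=|x|,\quad w=(s-1,y)\in\R^c,\quad \sigma=|w|,\quad \Gamma=\{\sigma=0\},\quad D=\{\sigma\le1/2\}.
\]
Thus $\Gamma$ is a unit $j$-sphere and $D$ is a tube around it. We denote the surface measure of $\Gamma$ by $\delta_\Gamma$. The word \emph{invariant} refers to the group $O(j+1)\times O(c-1)$, and $\mathcal G=O(j)\times O(c-1)$ is the subgroup that fixes $x_1$. We treat two cases together:
\[
\begin{array}{lllll}
\text{Case I (block):}& j=n-4,& c=4,& d=n,& r=|X|;\\[1mm]
\text{Case II (connector):}& j=3,& c=n-3,& d=4,& r=s.
\end{array}
\]
Write $K=K_c$, $T=T_c$, $\omega=|\Sp^{c-1}|$ and
\[
\beta_0=2jT/c .
\]
Since $j<c(d-2)$, we can fix a compact interval $I\subset(0,2(d-2)T)$ with $\beta_0$ in its interior. For $\beta\in I$ and small $\tau>0$, let
\[
\varepsilon=(\beta\tau)^{\frac1{d-1}},\qquad
b=b_\infty-\varepsilon G_d(r/\varepsilon),\qquad
b_\infty=-2T\tau+\varepsilon G_d(1/\varepsilon).
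\]
Then $\cM b=0$ and $b=-2T\tau$ on $\Gamma$. Moreover
\begin{equation}\label{b}
b_\infty\le-\tau/C,\qquad b-b_\infty=-\frac{\beta\tau}{d-2}\,r^{2-d}+O(\tau^3)\quad\text{in }C^\infty(D).
\end{equation}
In Case I the graph of $b$ is the upper half of a translate of $\varepsilon K_n$, which we call the \emph{central catenoid}. We put $b^-=b$ and $b^+=0$.

Fix smooth functions $\chi,\eta$ with values in $[0,1]$. We require $\chi=\chi(\sigma)$ to equal $1$ for $\sigma\le1/8$ and $0$ for $\sigma\ge1/4$. We require $\eta=0$ on $[0,3]$ and $\eta=1$ on $[4,\infty)$. For $\sigma\ge\tau$ define
\[
v_0^+=-\chi\tau G_c(\sigma/\tau),\qquad
v_0^-=\chi\tau G_c(\sigma/\tau)-2T\tau+\eta(\sigma/\tau)(b+2T\tau).
\]
The two graphs meet smoothly over $\sigma=\tau$ and form the \emph{neck}.

In Case II, the approximate solution $\Sigma_0$ is their union over $D$. In Case I we take the graphs over their whole domains and add the lower half of the central catenoid. Then $\Sigma_0$ has a top, a middle and a bottom sheet. We orient $\Sigma_0$ upward on the graph of $v_0^+$. In Case I the bottom sheet is then oriented upward too.

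Let $\rho$ be a smooth invariant function comparable to the distance in $\R^{n+1}$ from the set consisting of $\Gamma\times\{-T\tau\}$ and, in Case I, the centre of the central catenoid. Then $\rho\ge\tau/C$, and $\Sigma_0$ has uniformly bounded geometry at scale $\rho$. An estimate holds \emph{with derivatives} if it may be differentiated at the cost of a factor $C\rho^{-1}$ for each derivative.

An invariant function can be viewed as a function on the profile of $\Sigma_0$ in the $(w,z)$-space. After dilation by $1/\tau$ about $(0,-T\tau)$, the profiles converge to $K$ as $\tau\to0$. Local convergence of functions in this picture is called convergence \emph{on the neck}. Let $L_K$ be the Jacobi operator of $K$. Let $\eta_-$ be the function on $K$ that equals $\eta(|w|)$ on the lower half and $0$ on the upper half.

\begin{lemma}\label{error}
The mean curvature $H_0$ of $\Sigma_0$ is supported in the graphs of $v_0^\pm$ over $\{\sigma\le1/4\}$, and $|H_0|\le C(\tau/\rho)^{c-1}$ with derivatives. Uniformly in $\beta\in I$,
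\[
H_0\to L_K(\beta\eta_-w_1\nu_z)-j\nu_1\quad\text{on the neck.}
\]
\end{lemma}

\begin{proof}
The mean curvature of an invariant hypersurface equals that of its profile minus $j\nu_s/s$, where $\nu_s$ is the component of $\nu$ in the direction $x/s$. For the profile $\tau K$ this is $O((\tau/\sigma)^{c-1})$, and it converges to $-j\nu_1$ on the neck.

By \eqref{b}, the term $\eta(\sigma/\tau)(b+2T\tau)$ moves the dilated profile vertically by $\tau\beta\eta_-w_1+O(\tau^2)$ on compact sets. This gives the stated limit, and the bound for $\sigma\le4\tau$.

For $4\tau\le\sigma\le1/8$ and $u=\tau G_c(\sigma/\tau)$ we have
\[
|\cM(u+b)-\cM u-\cM b|\le C|\nabla b||\nabla^2u|+C|\nabla u||\nabla^2b|\le C(\tau/\sigma)^c .
\]
The cutoff $\chi$ contributes $O(\tau^{c-1})$. Derivatives are estimated in the same way.
\end{proof}

We need two approximate kernel elements. Let
\[
Z=(1-\eta(2\sigma/\tau))\,w_1/\sigma\quad\text{on the graphs of $v_0^\pm$},
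\]
and, in Case I,
\[
Z_*=(1-\eta(2|X|/\varepsilon))\,s/|X|\quad\text{on the central catenoid}.
\]
Both are extended by zero, and $Z_*=0$ in Case II.

Let $Y_l(x/s)$ be the $O(j)$-invariant spherical harmonic of degree $l$ with $Y_l(e_1)=\max|Y_l|=1$. The function $\widehat Z=Z_*Y_1$ is smooth. For invariant $\psi$,
\[
L(\psi Y_l)=Y_l\,(L-\Lambda s^{-2})\psi,\qquad \Lambda=l(l+j-1)\in\mathbb Z .
\]

Choose an invariant vector field $\bn$ along $\Sigma_0$ with $\bn\cdot\nu=1$. We take it bounded with derivatives, and vertical outside the part $\sigma\le2\tau$ of the neck and the part $|X|\le2\varepsilon$ of the central catenoid. The \emph{displacement} by $\phi$ is the hypersurface $P+\phi(P)\bn(P)$, and $H(\phi)$ is its mean curvature. Functions are carried over by this parametrization.

\begin{lemma}\label{conc}
Fix $0<\gamma<c-2$ and consider a sequence $\tau\to0$. Let $\Sigma$ be an invariant displacement of $\Sigma_0$ by a function that is $O(\tau^2)$ with derivatives. Let $l\ge0$, possibly depending on $\tau$. Let $\psi$ be invariant, with $\psi Y_l\in C^2(\Sigma)$ and $\psi=0$ on $\partial\Sigma$, and suppose that
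\[
(L-\Lambda s^{-2})\psi=f+\mu Z_*,\qquad
\sup\,(\rho/\tau)^\gamma|\psi|=1,\qquad \sup\,\rho^2(\rho/\tau)^\gamma|f|\to0 .
\]
Assume that $\mu=0$ if $l\ne1$, and that $\int\psi Z_*=0$ if $l=1$. Then, along a subsequence, $\tau^2\Lambda\to\kappa<\infty$ and $\psi$ converges on the neck to a nonzero solution $\psi_\infty=O(|w|^{-\gamma})$ of $L_K\psi_\infty=\kappa\psi_\infty$.
\end{lemma}

\begin{proof}
We first examine the central catenoid in Case I, assuming that $l$ is constant. Testing the equation for $\psi Y_l$ with $\widehat Z$ shows that $\mu'=\varepsilon^2(\varepsilon/\tau)^\gamma\mu$ is bounded. After dilation by $1/\varepsilon$, the functions $(\varepsilon/\tau)^\gamma\psi Y_l$ converge on $K_n$ to a solution $u=O(|X|^{-\gamma})$ of $Lu=\mu'_\infty\widehat Z$. By Lemma \ref{cat}(i), $\mu'_\infty=0$ and $u$ is a combination of the horizontal components of the normal. Its symmetry forces $u=0$ if $l\neq1$, and the orthogonality condition does so if $l=1$. Since $\mu'\to0$, the term $\mu Z_*$ can be absorbed in $f$.

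Now choose points $P$ with $(\rho/\tau)^\gamma|\psi|(P)\ge1/2$. Dilate by $1/\rho(P)$ about $P$, and multiply $\psi$ by $(\rho(P)/\tau)^\gamma$. On a ball of fixed radius about $P$, the new function $\tilde\psi$ is bounded. Where it is nonzero, it satisfies
\[
\Delta|\tilde\psi|\ge C^{-1}N|\tilde\psi|-C,\qquad N=\frac{\Lambda\rho(P)^2}{(s(P)+\rho(P))^2}.
\]
At a maximum point of $|\tilde\psi|-C|\cdot-P|^2$ this gives $N|\tilde\psi(P)|\le C$. Hence $N$ is bounded. There are two possibilities.

If $P$ approaches $\Gamma\times\{0\}$, then $s(P)\to1$ and $\Lambda\rho(P)^2$ is bounded. So $\tilde\psi$ solves a uniformly elliptic equation with bounded coefficients on the dilated profile, and it converges to a nonzero limit. If $\rho(P)/\tau$ is bounded, this is the assertion of the lemma. Otherwise the limit is defined on $\R^c$, possibly with one point removed.

If $P$ stays away from $\Gamma\times\{0\}$, then $s(P)\le C\rho(P)$. So $l$ is bounded, and we may assume that it is constant. We move $P$ in its orbit so that $Y_l(P)=1$. Then $\tilde\psi Y_l$ converges to a nonzero limit. By the first paragraph, its domain is not $K_n$. Up to scaling, the domain is therefore one of the following: $\R^n$ with at most one point removed, $\R^n\setminus(\Gamma\cup\{0\})$, or $D\setminus\Gamma$.

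On each of these flat domains, the modulus of the limit is subharmonic. It vanishes on $\partial D$ or tends to zero at infinity. Near the removed set it is $O(\operatorname{dist}^{-\gamma})$. That set has codimension at least $c$ and $\gamma<c-2$, so it is removable. The maximum principle shows that the limit is zero, a contradiction.
\end{proof}

\begin{proposition}\label{proj}
For $\beta\in I$ and small $\tau$ there are an invariant function $\phi$, vanishing on $\partial\Sigma_0$, and a number $\mu$ such that
\[
H(\phi)=\mu Z,\qquad |\phi|\le C\tau^2(\tau/\rho)^{c-3}\quad\text{with derivatives.}
\]
They depend continuously on $(\tau,\beta)$. As $\tau\to0$, uniformly in $\beta$,
\begin{equation}\label{force}
\mu\int_KZ\nu_1\to\omega(\beta-\beta_0),\qquad\text{where }\int_KZ\nu_1<0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\gamma=c-3$. We use H\"older norms at scale $\rho$. The norm $\|\phi\|_2$ is of class $C^{2,1/2}$ with weight $(\rho/\tau)^\gamma$, and $\|f\|_0$ is of class $C^{0,1/2}$ with weight $\rho^2(\rho/\tau)^\gamma$. Consider the invariant problem
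\begin{equation}\label{lin}
L\phi=f+\mu Z,\qquad\int\phi Z=0,\qquad\phi=0\ \text{ on }\partial\Sigma_0 .
\end{equation}
We claim that $\|\phi\|_2+\tau^2|\mu|\le C\|f\|_0$. If not, there is a sequence $\tau\to0$ on which the left side equals $1$ and $\|f\|_0\to0$. Passing to the limit on the neck and using Lemma \ref{cat}(i), we find $\tau^2\mu\to0$. By Schauder estimates, the weighted supremum of $\phi$ stays away from zero. Lemma \ref{conc} with $l=0$ now gives a nonzero decaying Jacobi field on $K$. It is $O(c-1)$-invariant, so it is a multiple of $\nu_1$. This contradicts $\int\phi Z=0$.

Problem \eqref{lin} is Fredholm of index zero. In Case I this holds because $\Delta$ is an isomorphism for decay rates $0<\gamma<n-2$ on an asymptotically flat manifold, and $|A|^2$ is a compact perturbation. So \eqref{lin} is uniquely solvable.

By Lemma \ref{error}, $\|H_0\|_0\le C\tau^2$. The derivative of $H$ at $0$ is $L+\bn^\top\!\cdot\nabla H_0$, and the second term has norm $O(\tau)$. On a ball $\|\phi\|_2\le C\tau^2$ we have $|\phi|/\rho=O(\tau)$, so the quadratic remainder has Lipschitz constant $O(\tau)$. The contraction principle gives $\phi$ and $\mu=O(1)$, continuous in the parameters. Schauder estimates give the bounds on higher derivatives.

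On the neck, $\phi/\tau^2\to\phi_\infty=O(|w|^{-\gamma})$ and $\mu\to\mu_\infty$, where
\[
L_Ku=j\nu_1+\mu_\infty Z,\qquad u=\phi_\infty+\beta\eta_-w_1\nu_z .
\]
Multiply by $\nu_1$ and integrate by parts. Only the term $-\beta w_1$ on the lower end contributes at infinity, and it gives
\[
\int_{|w|=R}(\nu_1\partial_{|w|}u-u\,\partial_{|w|}\nu_1)\to c\beta\int_{\Sp^{c-1}}w_1^2=\beta\omega .
\]
Since $j\int_K\nu_1^2=\beta_0\omega$ by Lemma \ref{cat}(iii), we obtain \eqref{force}.
\end{proof}

Let $\Sigma=\Sigma(\tau,\beta)$ be the displacement given by Proposition \ref{proj}. Over $2\tau\le\sigma\le1/2$, the two sheets next to the neck are graphs of functions $v^\pm$ with
\begin{equation}\label{sheets}
v^\pm-b^\pm=\mp\chi\tau G_c(\sigma/\tau)+O(\tau^{c-1}\sigma^{3-c})\quad\text{with derivatives.}
\end{equation}

We check that $\Sigma$ is embedded. Fix a large $R$. For $\sigma\le R\tau$ the profile is close to $\tau K$. For $\sigma\ge R\tau$, \eqref{b} gives
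\[
v_0^+-v_0^-\ge-b_\infty-2\tau G_c(R)\ge\tau/C .
\]
Hence $\Sigma$ is embedded. So is any further displacement of size $o(\tau)$ with gradient $o(1)$.

Let $U\subset\Sigma$ consist of the neck and the two adjacent sheets over $\sigma\le1/4$. Define
\[
\Lambda^*(\tau,\beta)=\max\Bigl\{\int_U\bigl(|A|^2\psi^2-|\nabla\psi|^2\bigr):\ \psi\in H^1_0(U),\ \int_Us^{-2}\psi^2=1\Bigr\}.
\]
This is a continuous function of $(\tau,\beta)$. Let $\psi^*$ be the corresponding positive eigenfunction, normalized by $\max\psi^*=1$. It is invariant and solves $L\psi^*=\Lambda^*s^{-2}\psi^*$. We call $(\tau,\beta)$ \emph{admissible} if
\[
\mu(\tau,\beta)=0\qquad\text{and}\qquad\Lambda^*(\tau,\beta)\in\mathbb Z+\tfrac12 .
\]

\begin{proposition}\label{adm}
Let $\kappa_0$ be the positive eigenvalue of $L_K$. As $\tau\to0$, uniformly in $\beta$, we have $\tau^2\Lambda^*\to\kappa_0$, and $\psi^*$ converges on the neck to a positive eigenfunction of $L_K$. Also $\psi^*\le Ce^{-\sigma/(C\tau)}$.

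For each small $\tau_0$ there is an admissible pair with $\tau\in[\tau_0,2\tau_0]$. Along admissible pairs, $\beta\to\beta_0$ as $\tau\to0$.
\end{proposition}

\begin{proof}
Test functions with compact support on $K$ give $\liminf\tau^2\Lambda^*\ge\kappa_0$. The bound $|A|\le C/\tau$ gives $\tau^2\Lambda^*\le C$. For a large fixed $R$ we therefore have $\Lambda^*s^{-2}-|A|^2\ge\kappa_0/(4\tau^2)$ on $\sigma\ge R\tau$. By comparison, $\psi^*$ attains its maximum in $\sigma\le R\tau$ and decays as stated. Its limit on the neck is a positive eigenfunction, so Lemma \ref{cat}(ii) gives $\tau^2\Lambda^*\to\kappa_0$.

For small $\tau_0$ there is thus a number $h\in\mathbb Z+\frac12$ with $\Lambda^*(2\tau_0,\beta)<h<\Lambda^*(\tau_0,\beta)$ for all $\beta\in I$. By \eqref{force}, $\mu$ has opposite signs at the two ends of $I$. The Poincar\'e--Miranda theorem gives a zero of $(\Lambda^*-h,\mu)$ in $[\tau_0,2\tau_0]\times I$. The last assertion follows from \eqref{force}.
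\end{proof}

From now on $(\tau,\beta)$ is admissible, so $\Sigma$ is minimal. We call it a \emph{block} in Case I and a \emph{connector} in Case II. Each end of a block is a minimal graph that tends to a constant like $O(|X|^{-1})$, with derivatives. Iterating the equation $\Delta u=O(|\nabla u|^2|\nabla^2u|)$ improves this to $O(|X|^{2-n})$.

We turn to perturbations that are only $\mathcal G$-invariant. We choose $\bn$ along $\Sigma$ as before, and $H(\phi)$ now refers to displacements of $\Sigma$. Let $\mathbb E$ be the completion, in the norm $\|\nabla\phi\|_{L^2}$, of
\[
\Bigl\{\phi\in C_c^\infty(\Sigma\setminus\partial\Sigma):\ \phi\text{ is $\mathcal G$-invariant},\ \int\phi\widehat Z=0\Bigr\}.
\]
With $q=2n$ in Case I and $q=n$ in Case II, put
\[
\|\phi\|_*^2=\sum_{i\le q}\int_\Sigma\rho^{2i-2}|\nabla^i\phi|^2,\qquad
\|f\|_{**}^2=\sum_{i\le q-2}\int_\Sigma\rho^{2i+2}|\nabla^if|^2 .
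\]
The Sobolev embedding at scale $\rho$ gives
\begin{equation}\label{sob}
|\nabla^i\phi|\le C\rho^{1-i-n/2}\|\phi\|_*\qquad\text{for }i<q-n/2 .
\end{equation}

\begin{proposition}\label{gap}
Let $(\tau,\beta)$ be admissible, with $\tau$ small. For each $\mathcal G$-invariant $f$ with $\|f\|_{**}<\infty$ there is a unique $\phi\in\mathbb E$ with $L\phi-f\in\R\widehat Z$. It satisfies
\[
\|\phi\|_*\le C\tau^{-2}\|f\|_{**}.
\]
\end{proposition}

\begin{proof}
The form $\int|A|^2\phi\phi'$ defines a compact self-adjoint operator on $\mathbb E$. It suffices to show that its spectrum is at distance at least $\tau^2/C$ from $1$. Indeed, Lemma \ref{hardy} then gives a unique solution of $L\phi=f+\mu\widehat Z$, with
\[
\|\phi/\rho\|_{L^2}+\|\nabla\phi\|_{L^2}\le C\tau^{-2}\|\rho f\|_{L^2}.
\]
Testing with $\widehat Z$ bounds $\|\mu\widehat Z\|_{**}$ by the same quantity. Elliptic estimates at scale $\rho$ give the higher derivatives.

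Suppose the spectral claim fails. Then there are admissible pairs with $\tau\to0$, and eigenvalues $(1+e)^{-1}$ with $e=o(\tau^2)$. The operator preserves the decomposition into spherical harmonics. So we may take eigenfunctions of the form $\psi Y_l$, and
\begin{equation}\label{eig}
(L-\Lambda s^{-2})\psi=-e|A|^2\psi+\mu Z_*,\qquad e=o(\tau^2).
\end{equation}
The side conditions of Lemma \ref{conc} hold. In Case I, \eqref{sob} shows that $\psi=O(|X|^{1-n/2})$ at infinity. We can therefore normalize by
\begin{equation}\label{norm}
\sup\,(\rho/\tau)^{c-5/2}|\psi|=1 .
\end{equation}
By Lemma \ref{conc}, $\tau^2\Lambda\to\kappa$ and $\psi\to\psi_\infty\ne0$ on the neck. Lemma \ref{small} shows that $\kappa=0$ is impossible.

If $\kappa>0$, Lemma \ref{cat}(ii) shows that $\psi_\infty$ is a nonzero multiple of the positive eigenfunction of $L_K$. Green's formula on $U$ and the decay of $\psi^*$ give
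\[
(\Lambda-\Lambda^*)\int_Us^{-2}\psi\psi^*=e\int_U|A|^2\psi\psi^*+O\bigl(\exp(-1/(C\tau))\bigr).
\]
The integral on the left has modulus at least $\tau^c/C$, and the right side is $o(\tau^c)$. Hence $\Lambda-\Lambda^*\to0$. This is impossible, because $\Lambda\in\mathbb Z$ and $\Lambda^*\in\mathbb Z+\frac12$.
\end{proof}

\begin{proposition}\label{pert}
There is $\vartheta>0$ with the following property. Let $(\tau,\beta)$ be admissible, with $\tau$ small. Let $\phi_0$ and $f$ be $\mathcal G$-invariant, with
\[
\rho^{i-1}|\nabla^i\phi_0|\le\vartheta\tau^2\quad(i\le q),\qquad
\|H(\phi_0)-f\|_{**}\le\vartheta\tau^{4+n/2}.
\]
Then there is $\phi\in\mathbb E$, depending continuously on the data, such that
\[
H(\phi_0+\phi)-f\in\R\widehat Z,\qquad \|\phi\|_*\le C\tau^{-2}\|H(\phi_0)-f\|_{**}.
\]
In particular $|\nabla^i\phi|\le C\tau^3\rho^{-i}$ for $i\le2$.

The same holds for a hyperplane and for $K_n$, with $\tau=\varepsilon=1$ and $\rho=1+|X|$. For the hyperplane we take $\widehat Z=0$.
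\end{proposition}

\begin{proof}
The space $H^{q-2}$ is an algebra on balls of dimension $n$. Apply this at scale $\rho$ and use $\rho\ge\tau/C$. It follows that on $\{\|\phi\|_*\le R\}$ the map
\[
\phi\mapsto H(\phi_0+\phi)-H(\phi_0)-L\phi
\]
has Lipschitz constant at most $C(\vartheta\tau^2+\tau^{-n/2}R)$ from $\|\cdot\|_*$ to $\|\cdot\|_{**}$, provided that this number is small. For $R=C\tau^{-2}\|H(\phi_0)-f\|_{**}$ it is at most $C\vartheta\tau^2$. Proposition \ref{gap} and the contraction principle give $\phi$, and \eqref{sob} gives the pointwise bound.

For the hyperplane the linear problem is Poisson's equation. For $K_n$ it is uniquely solvable by Lemma \ref{cat}(i) and the Fredholm alternative.
\end{proof}

When $\phi_0=0$, we say that the resulting hypersurface is obtained by \emph{forcing} $\Sigma$ with $f$. Forcing does not change the asymptotic heights of the ends.

\section{Proof of Theorem \ref{main}}\label{sec3}

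We use the coordinates $X=(\xi,x',y')$ of the introduction. For blocks we take $x=(\xi,x')$ and $y=y'$. For connectors we take $x=(\xi,y')$ and $y=x'$. In both cases $\mathcal G=O(n-4)\times O(3)$, and all functions below are $\mathcal G$-invariant.

We denote the parameters $\tau,\varepsilon$ of a connector by $t,\hat\varepsilon$. Thus $\hat\varepsilon$ is comparable to $t^{1/3}$. In this section $s,\sigma,\Gamma,D,\chi,b^\pm,b_\infty,\omega$ and $c=n-3$ refer to the connector. Let
\[
\cA=\{1/8\le\sigma\le1/4\},
\]
and let $V_D$ solve $-\Delta V_D=\omega\delta_\Gamma$ in $D$ with $V_D=0$ on $\partial D$.

We first solve the Dirichlet problem near a connector $E$. Suppose that $g=(g^+,g^-)$ satisfies
\begin{equation}\label{data}
\|g^\pm-b^\pm\|_{C^{n+1}(\partial D)}\le t^{33/5}.
\end{equation}
By the implicit function theorem there are solutions $\bar v^\pm$ of $\cM\bar v^\pm=0$ in all of $D$, with boundary values $g^\pm$ and $\|\bar v^\pm-b^\pm\|_{C^n(D)}\le Ct^{33/5}$.

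\begin{lemma}\label{conn}
For $t$ small and $g$ as in \eqref{data}, there is an embedded minimal displacement $E(g)\subset D\times[-Ct,Ct]$ of $E$. Over $\sigma\ge2t$ it consists of graphs $v_g^\pm$ with boundary values $g^\pm$. The functions
\begin{equation}\label{newf}
F^\pm(g)=\cM\bigl(\bar v^\pm+(1-\chi)(v_g^\pm-\bar v^\pm)\bigr)
\end{equation}
are smooth, are supported in $\cA$, and depend continuously on $g$. As $t\to0$, uniformly in $g$,
\begin{equation}\label{limf}
t^{4-n}F^\pm(g)\to\mp\Delta\bigl((1-\chi)V_D\bigr)\quad\text{in }C^\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $h^\pm=\bar v^\pm-b^\pm$. Let $\phi_0$ be the displacement that adds $\eta(\sigma/t)h^\pm$ to the graphs $v^\pm$ of $E$. Then $\rho^{i-1}|\nabla^i\phi_0|\le Ct^{28/5}$ for $i\le n$.

For $\sigma\ge4t$, the new mean curvature is, up to sign, the second difference
\[
\cM(v^\pm+h^\pm)-\cM v^\pm-\cM(b^\pm+h^\pm)+\cM b^\pm .
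\]
By \eqref{sheets} it is $O(t^{33/5}t^{c-1}\sigma^{-c})$. For $\sigma\le4t$ the mean curvature is $O(t^{33/5}t^{-2})$. Both bounds hold with $n-2$ derivatives, so
\[
\|H(\phi_0)\|_{**}\le Ct^{33/5+c/2-1}=Ct^{4+n/2+1/10}.
\]
Proposition \ref{pert} with $f=0$ gives $E(g)$. The displacement is $O(t^3)$ with two derivatives, so $E(g)$ is embedded. The function inside $\cM$ in \eqref{newf} equals $\bar v^\pm$ for $\sigma\le1/8$ and $v_g^\pm$ for $\sigma\ge1/4$. Hence $F^\pm(g)$ is supported in $\cA$. Smoothness and continuity follow from interior estimates.

The difference $u=v_g^\pm-\bar v^\pm$ vanishes on $\partial D$. On $\sigma\ge3t$ it solves a linear equation $\dv(\mathbf a\nabla u)=0$, where $\mathbf a\nabla u$ is the difference of the fields $\nabla v/\sqrt{1+|\nabla v|^2}$ of the two graphs. Extend $\mathbf a$ by the identity to $\sigma<3t$. It is uniformly elliptic and converges almost everywhere to the identity.

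The function $h=\dv\bigl(\mathbf a\nabla(\eta(\sigma/t)u)\bigr)$ is supported in $3t\le\sigma\le4t$. There $u=\mp tG_c(\sigma/t)+O(t^2)$ with two derivatives. The vertical flux of $tK$ is $\omega t^{c-1}=\omega t^{n-4}$. So $t^{4-n}h$ is bounded in $L^1$ and converges to $\pm\omega\delta_\Gamma$. By Lemma \ref{green} and interior estimates, $t^{4-n}u\to\mp V_D$ smoothly near $\cA$. Since $\bar v^\pm\to0$ smoothly there, \eqref{limf} follows.
\end{proof}

By \eqref{limf} we can fix $C_*$ such that, for small $t$, the functions $F^\pm(g)$ belong to
\[
\cF(t)=\bigl\{f:\ \operatorname{supp}f\subset\cA,\ \|f\|_{C^{2n,1}(\R^n)}\le C_*t^{n-4}\bigr\}.
\]
This set is convex, and it is compact in $C^{2n}$.

Let $V$ be the decaying solution of $-\Delta V=\omega\delta_\Gamma$ in $\R^n$. The function $V(0,y)$ is a positive multiple of $(1+|y|^2)^{(2-n)/2}$. Since $V$ is harmonic near $0$ and radial in $x$, it follows that $\partial_\xi V(0)=0$ and $\partial_\xi^2V(0)>0$. Fix $a_*\in(0,1/8)$ with
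\begin{equation}\label{astar}
\pm\partial_\xi V(\pm a_*e_1)>0 .
\end{equation}

\medskip
{\bf Position of the pieces.}
Write $k=3m+1$ or $k=3m+2$. Let $B_{m+1}$ be a horizontal hyperplane in the first case and $K_n$ in the second. For $i=1,\dots,m$, Proposition \ref{adm} provides a connector $E_i$ with arbitrarily small parameter $t_i$, and a block $B_i$ with
\[
\tau_i\in[t_i^6,2t_i^6].
\]
We choose $t_m$ first, then $t_{m-1}$, and so on. Put
\[
\lambda_i=\tau_i/\hat\varepsilon_i,\qquad \zeta_i=t_i^{\frac{n-4}{n-1}},\qquad \Theta_i=t_i^{n-4}\lambda_i^{n/2},
\]
and let $\Theta_{m+1}>0$ be a small fixed constant.

Each piece has its own coordinates, and these differ by translations and dilations as follows.
\begin{itemize}
\item The point $(X,z)$ in the coordinates of $E_i$ is the point $\bigl(e_1+\lambda_iX,\ \lambda_i(z-b_\infty)\bigr)$ in those of $B_i$. So the two necks lie along the spheres \eqref{link}.
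\item In the coordinates of $E_i$, the bottom sheet of $B_{i+1}$ is asymptotic to $z=0$. Its central catenoid has waist radius $\zeta_i$ and axis $X=a_ie_1$. Here $a_i\in[-a_*,a_*]$ is a free parameter.
\end{itemize}
If $B_{m+1}=K_n$, it is its own central catenoid. If $B_{m+1}$ is a hyperplane, it is $\{z=0\}$ in the coordinates of $E_m$, and there is no parameter $a_m$.

Given $f_i^\pm\in\cF(t_i)$, we regard $f_i^-$ as a function on the top sheet of $B_i$, and $f_i^+$ as a function on the bottom sheet of $B_{i+1}$. Both scale like mean curvature. We force each piece with the sum of the functions assigned to it.

Let $u_i^-$ and $u_i^+$ be the graph functions of these two sheets after forcing, in the coordinates of $E_i$. Then
\begin{equation}\label{ueq}
\cM u_i^\pm=f_i^\pm\quad\text{in }D .
\end{equation}
Whenever $a_i$ is defined, let
\[
\Phi_i=\int_{|X-a_ie_1|=1/8}\Bigl(\sqrt{1+|\nabla u|^2}\,e_1-\frac{\partial_\xi u\,\nabla u}{\sqrt{1+|\nabla u|^2}}\Bigr)\cdot\frac{X-a_ie_1}{|X-a_ie_1|},\qquad u=u_i^+ .
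\]
This is the flux of $e_1$ across a sphere that surrounds the central catenoid of $B_{i+1}$. The sphere is disjoint from $D$.

\begin{lemma}\label{blocks}
If $t_m,\dots,t_1$ are successively chosen small enough, the forced pieces exist for all $f_i^\pm\in\cF(t_i)$ and $|a_i|\le a_*$, and they depend continuously on these data. Moreover:
\begin{itemize}
\item[(i)] the boundary values $g_i^\pm=u_i^\pm|_{\partial D}$ satisfy \eqref{data};
\item[(ii)] $u_i^+\ge-Ct_i^{n-4}$ on $\{|X-a_ie_1|\ge3\zeta_i\}$, or on all of $\R^n$ if $B_{i+1}$ is a hyperplane;
\item[(iii)] if $f_i^+=F^+(g)$ for some $g$ satisfying \eqref{data}, and $a_i=\pm a_*$, then $\pm\Phi_i<0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $t_{i+1},\dots,t_m$ have been chosen, and drop the index $i$ from the parameters.

{\it The lower sheet.} On the part of the top sheet of $B_i$ over $D$, the function $\rho$ of the block is comparable to $\lambda$. Hence $\|f_i^-\|_{**}\le C\Theta_i$. The later choice of $t_{i-1}$ will ensure that $\|f_{i-1}^+\|_{**}\le\Theta_i$. Since $n\ge34$,
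\begin{equation}\label{dimension}
\Theta_i\,\tau^{-4-n/2}=t^{n-4}\hat\varepsilon^{-n/2}\tau^{-4}\le Ct^{\frac{5n}6-28}\to0 .
\end{equation}
So Proposition \ref{pert} applies to $B_i$. By \eqref{sob}, forcing changes the graph function in $C^{n+1}(D)$ by at most
\[
C\lambda^{-n/2}\tau^{-2}\Theta_i\le Ct^{n-16}.
\]
Next, $\operatorname{dist}(e_1+\lambda X,\Gamma_1)=\lambda(s+O(\lambda))$ in $C^\infty(D)$. Apply \eqref{sheets} to the block. In the coordinates of $E_i$, its unforced top sheet is the graph of
\[
b_\infty-\hat\varepsilon G_4(s/\hat\varepsilon)+O(t\lambda+\tau^3\lambda^{-2})=b^-+O(t^{20/3}).
\]
Since $20/3>33/5$, this proves (i) for $g_i^-$.

{\it The upper sheet.} Assume first that $B_{i+1}$ is not a hyperplane. In its coordinates, $D$ has size comparable to $\varepsilon_{i+1}/\zeta$ and lies at a comparable distance from the axis. Therefore
\[
\|f_i^+\|_{**}\le Ct^{n-4}\zeta^{-n/2}=C\zeta^{n/2-1}\le\Theta_{i+1}
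\]
for small $t$, as was required above.

Put $r=|X-ae_1|$. The function $u=u_i^+$ solves $\dv(\mathbf a\nabla u)=f_i^+$ on $r\ge3\zeta$, where $\mathbf a=(1+|\nabla u|^2)^{-1/2}$, and it tends to zero at infinity. Extend $\mathbf a$ by $1$ to $r<3\zeta$. It is uniformly positive and tends to $1$ almost everywhere as $t\to0$.

On $3\zeta\le r\le4\zeta$, the function $u$ is $C^2$-close at scale $\zeta$ to $\zeta G_n(r/\zeta)$. Since $\zeta^{n-1}=t^{n-4}$, we obtain
\[
\dv\bigl(\mathbf a\nabla(\eta(r/\zeta)u)\bigr)=f_i^++h,\qquad
\|h\|_{L^1}\le Ct^{n-4},\qquad\int h=-\mathfrak m\,t^{n-4}.
\]
Here $h$ is supported in $r\le4\zeta$, and $\frac12|\Sp^{n-1}|\le\mathfrak m\le2|\Sp^{n-1}|$.

Lemma \ref{green} gives $|u|\le Ct^{n-4}$ on $r\ge1/16$. Interior estimates near $\partial D$ then give (i) for $g_i^+$. Since $u>0$ on $r=3\zeta$, the maximum principle outside $\cA$ gives (ii). For a hyperplane, (i) and (ii) follow directly from Proposition \ref{pert} and \eqref{sob}.

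{\it The flux.} Consider a sequence $t\to0$ satisfying the hypothesis of (iii), along which $\mathfrak m$ converges. By \eqref{limf},
\[
t^{4-n}f_i^+\to\omega\delta_\Gamma+\Delta(\chi V_D).
\]
Lemma \ref{green} and interior estimates show that, smoothly near $r=1/8$,
\[
t^{4-n}u\to u_\infty=\frac{\mathfrak m\,r^{2-n}}{(n-2)|\Sp^{n-1}|}-V .
\]
The constant vector $e_1$ has zero flux across the sphere. Hence
\[
t^{8-2n}\Phi_i\to\int_{r=1/8}\Bigl(\tfrac12|\nabla u_\infty|^2e_1-\partial_\xi u_\infty\nabla u_\infty\Bigr)\cdot\nabla r=-\mathfrak m\,\partial_\xi V(ae_1).
\]
For the last equality, note that the vector field is divergence free for $0<r\le1/8$, and shrink the sphere to its centre. Now (iii) follows from \eqref{astar}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1: matching.} Consider the map
\[
f_i^\pm\mapsto F^\pm(g_i),\qquad a_i\mapsto\max\{-a_*,\min\{a_*,a_i+\Phi_i\}\},\qquad i=1,\dots,m .
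\]
By Lemmas \ref{conn} and \ref{blocks}, it sends a product of compact convex sets continuously into itself. Schauder's theorem gives a fixed point. Lemma \ref{blocks}(iii) excludes $a_i=\pm a_*$ at this point, so all the fluxes $\Phi_i$ vanish.

By \eqref{newf} and \eqref{ueq}, the functions $u_i^\pm$ and $\bar v^\pm+(1-\chi)(v^\pm_{g_i}-\bar v^\pm)$ have the same mean curvature in $D$ and the same boundary values. They coincide by the comparison principle. In particular $u_i^\pm=v_{g_i}^\pm$ for $1/4\le\sigma\le1/2$.

For each $i$, remove the graphs of $u_i^\pm$ over $D$ from the forced pieces, and insert $E_i(g_i)$. We obtain a connected, properly immersed hypersurface $M$ with $k$ ends. Its mean curvature has the form $\sum_i\mu_i\widehat Z_i$, with one term for each central catenoid.

By \eqref{sob}, each end is a graph that approaches a constant like $O(|X|^{1-n/2})$, with two derivatives. Thus $M$ is complete and $\int_M|A|^n<\infty$.

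\smallskip
{\bf Step 2: minimality.} The flux of $e_1$ across $|X|=R$ on an end is $O(R^{n-1}R^{-n})$, which tends to zero. Integrate the identity $\Delta\xi=H\nu_\xi$ over $M$. Integrate it also over the part of $M$ that is cut off by the sphere defining $\Phi_i$ and contains the waist of $B_{i+1}$. Since $\Phi_i=0$, we get
\[
\sum_{i'>i}\mu_{i'}\int_M\widehat Z_{i'}\nu_\xi=0\qquad\text{for }i=0,1,\dots,m .
\]
Each integral is nonzero, because $M$ is close to a catenoid on the support of $\widehat Z_{i'}$. So all $\mu_i$ vanish, and $M$ is a smooth minimal hypersurface.

\smallskip
{\bf Step 3: embeddedness.} Each forced piece is embedded, and so is each $E_i(g_i)$. In the coordinates of $E_i$ we have the following.
\begin{itemize}
\item The forced $B_i$ lies in $z\le b_\infty+C\tau_i^2/\lambda_i=b_\infty+o(t_i)$. Over $D$, its middle and bottom sheets lie in $z\le-\hat\varepsilon_i/C$.
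\item The forced $B_{i+1}$ consists of the graph in Lemma \ref{blocks}(ii) and of a part lying in $z\ge\zeta_i/C$.
\end{itemize}
Since $b_\infty\le-t_i/C$, the hyperplane $z=b_\infty/2$ separates these two pieces. Hence all the forced pieces are pairwise disjoint.

This hyperplane and $E_i(g_i)$ lie in the slab $S_i=\{|z|\le Ct_i\}$. In the coordinates of $B_i$, the slabs $S_{i-1}$ and $S_i$ have thickness $o(\varepsilon_i)$, and their distance is $(2T_n+o(1))\varepsilon_i$. So the slabs are pairwise disjoint, and $S_i$ meets only the forced pieces $B_i$ and $B_{i+1}$. Finally, $t_i=o(\hat\varepsilon_i)$ and $t_i=o(\zeta_i)$. Therefore, over $D$, the slab $S_i$ meets these pieces only in the two graphs that were removed. It follows that $M$ is embedded.

\smallskip
{\bf Step 4: topology.} Add a point to each end of $M$. Each sheet becomes a copy of $\Sp^n=\R^n\cup\{\infty\}$ with some balls and tubes removed. Consecutive sheets are glued by the identity along their common boundary.

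Cut along the waists of the central catenoids and fill in the balls. This expresses $\overline M$ as a connected sum of standard spheres and of $m$ manifolds of the form
\[
N=(\Sp^n\setminus\mathcal U_1)\ \cup_{\partial\mathcal U_1}\ \bigl(\Sp^n\setminus(\mathcal U_1\cup\mathcal U_2)\bigr)\ \cup_{\partial\mathcal U_2}\ (\Sp^n\setminus\mathcal U_2).
\]
The three parts come from the middle sheet of $B_i$, the top sheet of $B_i$ and the bottom sheet of $B_{i+1}$. The sets $\mathcal U_1,\mathcal U_2$ are disjoint tubular neighbourhoods of the spheres \eqref{link}.

An inversion centred at $-e_1$, followed by a translation along $e_1$, sends $\Gamma_1$ to the $x'$-space together with $\infty$. It sends $\Gamma_2$ to a round sphere in the $(\xi,y')$-space that surrounds the origin. Hence the link is isotopic to the pair of coordinate spheres $\Sp^{n-4}\times\{0\}$ and $\{0\}\times\Sp^3$ in $\Sp^n\subset\R^{n-3}\times\R^4$.

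Write points of $\Sp^n$ as $(p\cos\alpha,\,p'\sin\alpha)$, with $p\in\Sp^{n-4}$, $p'\in\Sp^3$ and $0\le\alpha\le\pi/2$. By uniqueness of tubular neighbourhoods, we may take $\mathcal U_1=\{\alpha<\pi/6\}$ and $\mathcal U_2=\{\alpha>\pi/3\}$. Then
\[
N=(\mathbb B^{n-3}\times\Sp^3)\ \cup\ (\Sp^{n-4}\times\Sp^3\times[0,1])\ \cup\ (\Sp^{n-4}\times\mathbb B^4),
\]
and both gluing maps are the identity of $\Sp^{n-4}\times\Sp^3$. This is the standard decomposition of $\Sp^n$. Hence $\overline M$ is diffeomorphic to $\Sp^n$.
\end{proof}

\appendix

\section{Expansions for the translation mode}\label{appA}

We use the notation of Section \ref{sec2}, in either case, along a sequence of admissible pairs with $\tau\to0$. For invariant functions we write
\[
\langle f,f'\rangle=|\Sp^j|^{-1}\int_\Sigma ff' .
\]
By \eqref{b}, $(b-b_\infty)/\tau$ converges on $D$ to the harmonic function $b_0=-\beta_0r^{2-d}/(d-2)$. Let $\theta$ be the value of $\Delta_yb_0$ on $\Gamma$. Then $\theta=(c-1)\beta_0$ in Case I and $\theta=0$ in Case II.

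Since $\nu_sY_1$ is a component of the normal of $\Sigma$, we have
\begin{equation}\label{transl}
(L-js^{-2})\nu_s=0 .
\end{equation}
The function $h=\partial_sb/\sqrt{1+|\nabla b|^2}$ satisfies the same equation on the graph of $b$. On $U$, let $\eta_-$ equal $\eta(\sigma/\tau)$ on the lower sheet and $0$ on the upper one. Define
\[
J=\chi\,(\nu_s-\eta_-h),\qquad \cR=(L-js^{-2})J
\]
on $U$, and extend both functions by zero.

\begin{lemma}\label{exp}
We have $|J|\le C(\tau/\rho)^{c-1}$ and $|\cR|\le C\tau^{-1}(\tau/\rho)^c$. On the neck, $J\to\nu_1$ and $\tau\cR\to-\beta_0L_K\eta_-$. Moreover
\begin{equation}\label{RJ}
\tau^{-c}\langle\cR,J\rangle\to\beta_0^2\int_K\eta_-L_K\eta_--\omega\theta .
\end{equation}
\end{lemma}

\begin{proof}
The bound on $J$ follows from \eqref{sheets}, and it holds with derivatives. It gives the bound on $\cR$ for $\sigma\ge1/8$.

For $\sigma\le1/8$, \eqref{transl} gives $\cR=-(L-js^{-2})(\eta_-h)$. Since $h/\tau\to\partial_sb_0$ smoothly and $\partial_sb_0=\beta_0$ on $\Gamma$, the limits on the neck follow.

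On a minimal graph, $L=\mathbf g^{ab}\partial_a\partial_b+|A|^2$ in the horizontal coordinates, where $\mathbf g$ is the induced metric. For $\sigma\ge4\tau$ we subtract the equation of $h$ on the graph of $b$ and use \eqref{sheets}. For $\sigma\le4\tau$ we have $\cR=O(\tau^{-1})$. Together these give
\begin{equation}\label{Rfine}
|\cR|\le C\tau^{-1}(\tau/\rho)^{2c}+C(\tau/\rho)^c\qquad\text{for }\sigma\le1/8 .
\end{equation}

Since $J$ has compact support, \eqref{transl} gives $\langle\cR,\nu_s\rangle=0$. Hence
\[
\langle\cR,J\rangle=\langle\cR,J-\nu_s\rangle .
\]
On $\sigma\le1/8$ we have $J-\nu_s=-\eta_-h$. The second term in \eqref{Rfine} contributes $O(\tau^{c+1}|\log\tau|)$, and the first term is integrable after dilation. So this region gives the first term in \eqref{RJ}.

On $1/8\le\sigma\le1/4$, the upper sheet contributes $O(\tau^{2c-2})$. For the lower sheet, \eqref{sheets} shows that $\tau^{1-c}(v^--b)$ converges smoothly on $0<\sigma<1/2$ to a function $V_0$. This function is harmonic, and $V_0=\sigma^{2-c}/(c-2)+O(\sigma^{3-c})$ with derivatives. So $\Delta V_0=-\omega\delta_\Gamma$. On $1/8\le\sigma\le1/4$ we have
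\[
\tau^{1-c}\cR\to(\Delta-js^{-2})(\chi\partial_sV_0),\qquad\tau^{-1}(J-\nu_s)\to-\partial_sb_0 .
\]
The remaining contribution to \eqref{RJ} is therefore
\[
-\frac1{|\Sp^j|}\sum_{i=1}^{j+1}\int_{\sigma\ge1/8}\partial_{x_i}b_0\;\Delta(\chi\partial_{x_i}V_0).
\]
The compactly supported distribution $\Delta(\chi\partial_{x_i}V_0)$ annihilates the harmonic function $\partial_{x_i}b_0$. In $\sigma<1/8$ it equals $-\omega\partial_{x_i}\delta_\Gamma$. So the $i$-th integral equals $-\omega\int_\Gamma\partial_{x_i}^2b_0$. The contribution is thus $\omega\Delta_xb_0|_\Gamma=-\omega\theta$.
\end{proof}

\begin{lemma}\label{small}
There is no sequence of solutions of \eqref{eig} and \eqref{norm} that satisfies the side conditions of Lemma \ref{conc} and $\tau^2\Lambda\to0$.
\end{lemma}

\begin{proof}
Suppose there is one. By Lemmas \ref{conc} and \ref{cat}(i), $\psi\to\alpha_0\nu_1$ on the neck, with $\alpha_0\ne0$. Put
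\[
\alpha=\frac{\langle\psi,Z\rangle}{\langle J,Z\rangle}\to\alpha_0,\qquad\psi_1=\psi-\alpha J .
\]
Then $\langle\psi_1,Z\rangle=0$, and
\begin{equation}\label{psi1}
(L-\Lambda s^{-2})\psi_1=-\alpha\cR+\alpha(\Lambda-j)s^{-2}J-e|A|^2\psi+\mu Z_* .
\end{equation}
By Lemma \ref{exp}, the first three terms on the right are bounded by $C(\tau+\tau^2\Lambda)\rho^{-2}(\tau/\rho)^{c-3}$. We claim that
\begin{equation}\label{psi1est}
|\psi_1|\le C(\tau+\tau^2\Lambda)(\tau/\rho)^{c-3}.
\end{equation}
Otherwise, normalize $\psi_1$ and apply Lemma \ref{conc} with $\gamma=c-3$. The side conditions still hold, since $J$ and $Z_*$ have disjoint supports. The limit on the neck is a nonzero multiple of $\nu_1$ that is orthogonal to $Z$, which is impossible.

Testing \eqref{eig} with $J$ gives
\begin{equation}\label{test}
(\Lambda-j)\langle\psi,s^{-2}J\rangle=\alpha\langle\cR,J\rangle+\langle\cR,\psi_1\rangle+O(|e|\tau^{c-2}).
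\end{equation}
By \eqref{norm}, $|\psi J|\le C(\tau/\rho)^{2c-7/2}$, and $2c-7/2>c$. Dominated convergence and Lemma \ref{cat}(iii) give
\[
\tau^{-c}\langle\psi,s^{-2}J\rangle\to2\alpha_0\omega T/c .
\]
By \eqref{psi1est}, $|\langle\cR,\psi_1\rangle|\le C\tau^c(1+\tau\Lambda)$. So \eqref{test} implies $|\Lambda-j|\le C(1+\tau\Lambda)$. Thus $\Lambda$ is bounded, and we may assume that it is constant.

Now \eqref{psi1} and \eqref{psi1est} show that $\psi_1/\tau$ converges on the neck to a decaying solution $\psi_0$ of $L_K\psi_0=\alpha_0\beta_0L_K\eta_-$. The function
\[
W=\eta_--\frac{\psi_0}{\alpha_0\beta_0}
\]
is a Jacobi field with limit $1$ on the lower end and $0$ on the upper end. Divide \eqref{test} by $\alpha_0\tau^c$ and pass to the limit. Using \eqref{RJ} and Lemma \ref{cat}(iv), we obtain
\[
(\Lambda-j)\frac{2\omega T}c=\beta_0^2\int_KWL_K\eta_--\omega\theta=-\frac{\beta_0^2(c-1)\omega}{2T}-\omega\theta .
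\]
Since $\beta_0=2jT/c$, this says that
\[
\Lambda=j-\frac{c-1}c\,j^2-\frac{c\,\theta}{2T}.
\]
The right side is negative, because $j\ge3$, $c\ge4$ and $\theta\ge0$. This contradicts $\Lambda=l(l+j-1)\ge0$.
\end{proof}

\section{Auxiliary estimates and lemmas}\label{appB}

\begin{lemma}\label{cat}
Let $d\ge3$. The following hold on $K_d$.
\begin{itemize}
\item[(i)] A Jacobi field that tends to zero at both ends is a combination of $\nu_1,\dots,\nu_d$. If $u$ tends to zero at both ends and $Lu$ has compact support, then $\int\nu_1Lu=0$.
\item[(ii)] The operator $L$ has exactly one positive eigenvalue. It is simple and has a positive eigenfunction. Every bounded solution of $Lu=\kappa u$ with $\kappa>0$ is a multiple of this eigenfunction.
\item[(iii)] $\int\nu_1^2=2|\Sp^{d-1}|T_d/d$.
\item[(iv)] If $W$ is a Jacobi field with limit $1$ on the lower end and $0$ on the upper end, then $\int WL\eta_-=-(d-1)|\Sp^{d-1}|/(2T_d)$.
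\end{itemize}
\end{lemma}

\begin{proof}
Write $r=|w|$. The first statement of (i) is well known, see \cite{FP,KP}, and we recall the argument. Expand in spherical harmonics. In degree $0$ the solutions are spanned by $\nu_z$ and $P\cdot\nu$. Their limits at the upper and lower ends are $(1,-1)$ and $(T_d,T_d)$, so no nontrivial combination decays at both ends. In degree $1$ the radial factors are $r^{1-d}$ and an unbounded one, which comes from rotations. In degree at least $2$, a decaying radial factor is $o(r^{1-d})$. The maximum principle, applied to its quotient by $r^{1-d}$, shows that it vanishes. The second statement of (i) is Green's formula.

By the theorem of L.-F.~Tam and D.~Zhou \cite{TZ}, $K_d$ has Morse index one. Since $|A|\to0$ at infinity, a bounded solution with $\kappa>0$ decays exponentially. This proves (ii).

The area element on each half is $r^{d-1}(1-r^{2-2d})^{-1/2}dr$ times that of $\Sp^{d-1}$. The spherical mean of $\nu_1^2$ is $r^{2-2d}/d$. This gives (iii).

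For (iv), note that $\int\nu_iL\eta_-=0$ by parity. By (i) we may therefore assume that $W=(P\cdot\nu-T_d\nu_z)/(2T_d)$. On the lower end,
\[
W=1-\frac{d-1}{2T_d(d-2)}\,r^{2-d}+O(r^{2-2d}).
\]
By Green's formula, $\int WL\eta_-$ is the limit of $-\int_{r=R}\partial_rW$ on that end. This is the stated value.
\end{proof}

\begin{lemma}\label{hardy}
On $\Sigma$ we have $\int\rho^{-2}\phi^2\le C\int|\nabla\phi|^2$ for all $\phi\in C_c^\infty(\Sigma\setminus\partial\Sigma)$.
\end{lemma}

\begin{proof}
For $N\ge3$, $r_0>0$ and $u$ vanishing for large $r$, integration by parts gives
\begin{equation}\label{h1}
\int_{r_0}^\infty u^2r^{N-3}\,dr\le\frac4{(N-2)^2}\int_{r_0}^\infty(u')^2r^{N-1}\,dr .
\end{equation}
No condition at $r_0$ is needed.

Remove from $\Sigma$ the part $\sigma\le2\tau$ of the neck and the part $|X|\le2\varepsilon$ of the central catenoid. What remains is a union of graphs of bounded slope. On each of them we first bound $\int\phi^2$ over the fixed connected region where $\sigma\ge1/8$ and $1/8\le|X|\le3$. In Case I this follows from \eqref{h1} on $|X|\ge2$ and the Poincar\'e inequality. In Case II it follows from the boundary condition.

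Next we apply \eqref{h1} to $\chi\phi$ in the variable $\sigma$, with $N=c$. In Case I we also apply it to a cutoff of $\phi$ near the origin, with $N=n$. This proves the inequality on the graphs. The removed parts are controlled by the Poincar\'e inequality at scale $\tau$ on the profiles of the neck, and at scale $\varepsilon$ on the central catenoid.
\end{proof}

\begin{lemma}\label{green}
Let $\Omega$ be the interior of $D$, or $\R^n$. Let $\mathbf a_i$ be symmetric matrix fields with uniform ellipticity bounds, converging almost everywhere to the identity. Let $h_i\in L^\infty$ be supported in a fixed compact subset of $\Omega$ and bounded in $L^1$. Suppose that $\dv(\mathbf a_i\nabla u_i)=h_i$, and that $u_i$ vanishes on $\partial\Omega$ or at infinity. Then
\[
|u_i(X)|\le C\int|X-X'|^{2-n}|h_i(X')|\,dX' .
\]
If $h_i$ converges weakly to a measure $h$, then $u_i$ converges in $L^1_{\rm loc}$ to the solution of $\Delta u=h$ with the same boundary condition.
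\end{lemma}

\begin{proof}
By \cite{GW}, the Green function of such an operator on a bounded domain is at most $C|X-X'|^{2-n}$, and its gradient is bounded in weak $L^{n/(n-1)}$. The constants depend only on $n$ and the ellipticity bounds. By exhaustion, the same holds on $\R^n$.

This gives the pointwise estimate. For $1<p<n/(n-1)$, it also bounds $u_i$ in $W_0^{1,p}(\Omega)$ or in $W^{1,p}_{\rm loc}(\R^n)$, respectively. Any weak limit solves $\Delta u=h$ with the stated boundary condition, and this solution is unique.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} M.~T. Anderson, The compactification of a minimal submanifold in Euclidean space by the Gauss map, IHES preprint, 1984.

\bibitem{AM} S. Aryan and A.~D. McWeeney, On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions, arXiv:2602.16048.

\bibitem{CG} O. Chodosh and M. Gianocca, Minimal hypersurfaces of Morse index one, arXiv:2607.27444.

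\bibitem{Co} A. Coutant, \emph{D\'eformation et construction de surfaces minimales}, Ph.D. thesis, Universit\'e Paris-Est, 2012.

\bibitem{FP} S. Fakhi and F. Pacard, Existence result for minimal hypersurfaces with a prescribed finite number of planar ends, \emph{Manuscripta Math.} 103 (2000), 465--512.

\bibitem{GW} M. Gr\"uter and K.-O. Widman, The Green function for uniformly elliptic equations, \emph{Manuscripta Math.} 37 (1982), 303--342.

\bibitem{KP} S. Kaabachi and F. Pacard, Riemann minimal surfaces in higher dimensions, \emph{J. Inst. Math. Jussieu} 6 (2007), 613--637.

\bibitem{Ka} N. Kapouleas, Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I, \emph{J. Differential Geom.} 106 (2017), 393--449.

\bibitem{Li} C. Li, Index and topology of minimal hypersurfaces in $\R^n$, \emph{Calc. Var. Partial Differential Equations} 56 (2017), Paper No. 180.

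\bibitem{LR} F.~J. L\'opez and A. Ros, On embedded complete minimal surfaces of genus zero, \emph{J. Differential Geom.} 33 (1991), 293--300.

\bibitem{MMP} F. Mahmoudi, R. Mazzeo and F. Pacard, Constant mean curvature hypersurfaces condensing on a submanifold, \emph{Geom. Funct. Anal.} 16 (2006), 924--958.

\bibitem{MM} A. Malchiodi and M. Montenegro, Boundary concentration phenomena for a singularly perturbed elliptic problem, \emph{Comm. Pure Appl. Math.} 55 (2002), 1507--1568.

\bibitem{MPR} W.~H. Meeks III, J. P\'erez and A. Ros, Bounds on the topology and index of minimal surfaces, \emph{Acta Math.} 223 (2019), 113--149.

\bibitem{Sc} R. Schoen, Uniqueness, symmetry, and embeddedness of minimal surfaces, \emph{J. Differential Geom.} 18 (1983), 791--809.

\bibitem{TZ} L.-F. Tam and D. Zhou, Stability properties for the higher dimensional catenoid in $\R^{n+1}$, \emph{Proc. Amer. Math. Soc.} 137 (2009), 3451--3461.

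\bibitem{Tr} M. Traizet, An embedded minimal surface with no symmetries, \emph{J. Differential Geom.} 60 (2002), 103--153.

\end{thebibliography}

\end{document}
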